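\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\title{Locally Motivic Galois Representations and the Hasse Principle for Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
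\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\rightiso}{\stackrel{\cong}{\rightarrow}}

\usepackage{hyperref}

\begin{document}

\begin{abstract}
We construct adelic Galois representations with $G$-structure which come from a point of a Shimura variety over every completion of a number field, with matching crystalline realisations, but from no point over any number field. We show that finite descent does not account for all failures of the Hasse principle on twists of projective Shimura varieties. For $g \geq 3$, we show that even the \'etale Brauer--Manin obstruction does not account for all failures of the integral Hasse principle on twists of Siegel modular varieties of genus $g$. All the results are unconditional.
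\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A point of a Shimura variety ought to be a motive with $G$-structure. In practice one handles such a motive through its realisations. A point over a number field $K$ gives a representation $\Gamma_K \rightarrow G(\Af)$ of the absolute Galois group. In the abelian type case, Lovering \cite{lov} attaches to its integral $p$-adic points filtered $F$-crystals with $G$-structure, and shows that the two realisations correspond under $p$-adic Hodge theory.

This paper concerns the converse question: which systems of realisations come from a point? The strongest local condition one can impose on a representation $\Gamma_K \rightarrow G(\Af)$ is that, for every place $v$, its restriction to $\Gamma_{K_v}$ should come from a $K_v$-point. We call such a representation \emph{locally motivic}. It automatically has every local property that the realisations of a point have, including the right filtered $F$-crystals. The Fontaine--Mazur conjecture suggests that it should come from a $K$-point. In Diophantine terms, descent along finite \'etale covers should then be the only obstruction to the Hasse principle on a Shimura variety and its twists.

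There are several results in this direction. Helm and Voloch \cite{hv} prove a form of the statement for integral points on twists of modular curves over $\Q$, and Baldi and Grossi \cite{bg} extend it to Hilbert modular varieties, conditionally also over totally real fields. Patrikis, Voloch and Zarhin \cite{pvz} treat a general class of adelic points of $\cA_g$, assuming standard conjectures, and there are conditional analogues for K3 surfaces \cite{baldi, klev}. It is also shown in \cite{pvz} that the section conjecture fails for $\cA_g$ if no local condition is imposed.

We show that the general statement is false. Write $V_fA$ for the adelic Tate module of a polarised abelian variety $A$, with its Weil pairing $\psi$. If $u$ is a symmetric automorphism of $A$ up to isogeny, write $V_fA\langle u \rangle$ for the same Galois module with the pairing $\psi(ux,y)$.

\begin{thmA}
Fix a PEL datum of type C, whose algebra $B$ has centre $F$. Let $A$ be an abelian variety of this type over a totally imaginary number field $K$, with good reduction everywhere and with $\End^0_B(A_{\bar K}) = F$. Let $u \in F^\times$ have positive norm without being totally positive. Then $V_fA\langle u\rangle$ is the Tate module of an abelian variety of the same type over every completion of $K$, and over no finite extension of $K$.
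\end{thmA}

Such a $u$ exists whenever $F \neq \Q$. If $[F:\Q] \geq 3$ one can choose $u$ so that the conclusion holds even when pairings are only considered up to scalars in $\Af^\times$, that is, for $G(\Af)$-conjugacy classes of representations (\ref{main C}). The abelian variety we construct over $K_v$ has the same $p$-divisible group as $A$, where $v \mid p$. So the \'etale and crystalline realisations together cannot detect the failure of the Riemann positivity condition.

For the next two theorems, a \emph{twist} of a connected Shimura variety means a form obtained by prescribing a Galois action on the level structure. Thus the twists of $\cA_g(N)$ classify principally polarised abelian varieties with a symplectic isomorphism between their $N$-torsion and a given Galois module.

\begin{thmB}
There is a number field $K$ and a twist $X/K$ of a smooth projective connected unitary Shimura variety of dimension $9$ such that $X(K)$ is empty, while some adelic point of $X$ survives descent along every torsor under every finite $K$-group.
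\end{thmB}

In the language of \cite{hs}, the fundamental exact sequence of $X$ has a section which comes from a point over each completion, although $X$ has no rational point.

\begin{thmC}
For each $g \geq 3$ there is a number field $L$ with the following property. For every finite set $S$ of places of $L$ there is a twist $X/L$ of some $\cA_g(N)$ which has no $S$-integral point, but whose \'etale Brauer--Manin set contains a point that is integral at all finite places.
\end{thmC}

The first varieties for which the \'etale Brauer--Manin obstruction is insufficient were found by Poonen \cite{poonen}; see also \cite{hask, smeets}. They are built as fibrations over a base with few rational points. As far as we know, Theorems B and C give the first examples of their kind among Shimura varieties.

We should say what is not achieved. We do not obtain a corrected characterisation of the realisations that do come from points. For the projective varieties of Theorem B we cannot control the Brauer--Manin obstruction, and in Theorem C we cannot exclude rational points with bad reduction outside $S$. The missing inputs are described in (\ref{final}).

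Here is the plan. In \S\ref{S2} we attach to each realisation a twisted tower of Shimura varieties, whose points are the abelian varieties with that realisation. We explain how Faltings' theorem lets one pass from the tower to a finite level, and we prove a lemma on the cohomology of congruence subgroups.

In \S\ref{S3} we construct the examples. For Theorem A, we use the extra endomorphisms of the reduction of $A$ to trade the indefinite pairing for a definite one, and then lift by Serre--Tate theory. The only obstruction is a product of signs. This is a case of the Kottwitz invariant \cite{kot}, and the change of polarisation is the twisting used in \cite{kot, kis} to count points modulo $p$; see \cite{vhs} for recent work on mod $p$ comparisons between Shimura varieties. Our observation is that one global choice kills the invariant at all places at once. For Theorem B, we use a finite group whose centraliser has fewer determinants than the centraliser of any of its proper subgroups. Blasius \cite{bla} used groups of this kind to produce multiplicities for $SL(n)$. For Theorem C, we show that Brauer classes on the genus $g$ tower are, up to a bounded exponent, constant on the genus $2$ tower. The idea here comes from proofs of excision in algebraic $K$-theory \cite{sw}; compare \cite{cal}.

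\section{Realisations and twisted towers}
\label{S2}

\subsection{Realisations}

\subsubsection{}
Number fields are taken inside $\bar{\Q} \subset \C$. A \emph{PEL datum} consists of a simple $\Q$-algebra $B$ with a positive involution $*$, a finite $B$-module $V$ with a nondegenerate alternating form $\psi$ satisfying $\psi(bx,y) = \psi(x,b^*y)$, and a $B$-linear complex structure $h$ on $V_\R$ polarised by $\psi$. Let $F$ be the totally real field of central elements of $B$ fixed by $*$. Let $H$ be the group of $B$-linear isometries of $V$, let $G$ be the group of $B$-linear similitudes with multiplier in $\mathbb{G}_m$, and let $\fX^+$ be the $H(\R)$-orbit of $h$.

We use only two kinds of data. In the \emph{symplectic case} (type C), $H_{\bar\Q}$ is a product of symplectic groups, and $F$ is the centre of $B$. In the \emph{unitary case}, $B$ is a CM field and $H$ is the unitary group of a hermitian space. In both cases $(V,\psi)$ is determined by its localisations at all places.

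\subsubsection{}
Let $k$ be a field containing the reflex field. An \emph{object} over $k$ is an abelian variety $A/k$ with a map $B \rightarrow \End^0(A)$ and a positive rational multiple $\lambda$ of a polarisation. We require that the Rosati involution induces $*$, and that $\operatorname{Lie} A$ satisfies the determinant condition attached to $h$ \cite[\S5]{kot}. An isomorphism of objects is a $B$-linear quasi-isogeny which preserves $\lambda$ exactly.

Let $K$ be a number field containing the reflex field. A \emph{realisation} over $K$ is a $B \otimes \Af$-module $\bV$ with an alternating pairing into $\Af(1)$ and a compatible action of $\Gamma_K$, subject to two conditions.
\begin{itemize}
\item The group $\Gamma_K$ preserves a $\hat\Z$-lattice and acts continuously on it.
\item If one forgets the Galois action, $\bV$ is isomorphic to $V \otimes \Af$ with the pairing $2\pi i \psi$.
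\end{itemize}
A choice of such an isomorphism turns $\bV$ into a representation $\Gamma_K \rightarrow G(\Af)$ whose multiplier is the cyclotomic character.

We say that $\bV$ is \emph{motivic} over an extension $k/K$ if there is an object $A$ over $k$ and a $\Gamma_k$-equivariant $B$-linear isometry $\bV \rightiso V_fA$. We say that it is \emph{locally motivic} if it is motivic over $K_v$ for every place $v$. The condition is empty at a complex place.

\subsection{The tower of a realisation}

\subsubsection{}
\label{tower}
Let $\tX_\bV(\bar K)$ be the set of isomorphism classes of pairs $(A,\eta)$, where $A$ is an object over $\bar K$ and $\eta: \bV \rightiso V_fA$ is a $B$-linear isometry. The group $H(\Af)$ of $B$-linear isometries of $\bV$ acts on the right through $\eta$. The group $\Gamma_K$ acts by
$$\sigma(A,\eta) = (\sigma A, \sigma \circ \eta \circ \sigma^{-1}).$$
The two actions are related by $\sigma(xg) = \sigma(x) \cdot \sigma g \sigma^{-1}$. Complex uniformisation \cite[\S4]{del}, \cite[\S8]{kot} gives
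$$\tX_\bV(\C) = H(\Q) \backslash \fX^+ \times H(\Af).$$

Choose a lattice $T \subset \bV$ stable under $\Gamma_K$ and under an order of $B$. For $N \geq 3$ let $U(N) \subset H(\Af)$ be the group of elements which preserve $T$ and act trivially on $T/NT$. It is normalised by $\Gamma_K$. Over the finite extension of $K$ which trivialises $T/NT$, the quotient $\tX_\bV/U(N)$ is a union of connected components of the usual canonical model for $G$. By Galois descent it is therefore a smooth quasiprojective $K$-variety $X_\bV(N)$. It carries a universal abelian scheme, whose fibre at $(A,\eta)$ has Tate module $\eta(T)$.

We regard $\tX_\bV$ as the $K$-scheme $\varprojlim_N X_\bV(N)$. Pairs $(A,\eta)$ have no nontrivial automorphisms, so for every extension $k/K$,
$$\bV \text{ is motivic over } k \iff \tX_\bV(k) \neq \emptyset.$$

\subsubsection{}
\label{components}
By strong approximation \cite[\S2]{del}, $\tX_\bV$ is geometrically connected in the symplectic case. In the unitary case, with $B = E$ and $H(\R)$ noncompact, the determinant identifies the set of geometric components with $E^1(\Q) \backslash E^1(\Af)$. Here $E^1$ is the torus of elements of norm one over $F$.

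\subsection{Passing to finite level}
In this subsection $\tX \subset \tX_\bV$ is a geometric component which is stable under $\Gamma_K$, and $X(N)$ is its image in $X_\bV(N)$. So $X(N)$ is a twist of a connected Shimura variety.

\subsubsection{}
\label{integral}
We call a point of $X(N)$ \emph{integral} at a finite place $v$ if its abelian variety has good reduction at $v$, and $S$\emph{-integral} if it is integral outside $S$. When $B = \Q$, $T$ is self-dual and $12 \mid N$, this is integrality on the model obtained by normalising $\cA_{g,\cO_K}$ in $X(N)$.

\begin{lem}
\label{finite level}
Suppose $\tX(K) = \emptyset$, and let $S$ be a finite set of places. Then $X(N)$ has no $S$-integral $K$-point when $N$ is sufficiently divisible. If $X(3)$ is projective, then $X(N)(K) = \emptyset$ when $N$ is sufficiently divisible.
\end{lem}
\begin{proof}
Let $\Sigma_N$ be the set of $S$-integral points of $X(N)(K)$. A point of $\Sigma_N$ gives an abelian variety over $K$ with good reduction outside $S$ and a polarisation of fixed degree. There are finitely many of these by Faltings \cite{fal}. Each has finitely many actions of our order compatible with the Rosati involution, because the generators of the order must go to endomorphisms of prescribed Rosati norm. There are also finitely many level structures. So $\Sigma_N$ is finite. An inverse limit of nonempty finite sets is nonempty, and $\varprojlim \Sigma_N \subset \tX(K)$. Hence some $\Sigma_N$ is empty, and then so is $\Sigma_{N'}$ for every multiple $N'$ of $N$.

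If $X(3)$ is projective, then for some $S$ it extends, with its abelian scheme, to a projective scheme over $\cO_{K,S}$. For $3 \mid N$, every $K$-point of $X(N)$ is then $S$-integral.
\end{proof}

\subsubsection{}
\label{csp}
The complex manifolds $X(N)(\C)$ are quotients $\Gamma(N) \backslash \fX^+$, where the $\Gamma(N)$ form a cofinal family of congruence subgroups of $H^{der}(\Q)$. Therefore $\pi_1(\tX_{\bar K}) = \varprojlim \widehat{\Gamma(N)}$ is the congruence kernel of $H^{der}$. We use the following two cases in which it is known to be trivial.
\begin{enumerate}
\item $H = \Sp_{2g}/\Q$ with $g \geq 2$ \cite{bms}.
\item $H^{der}$ is the special unitary group of a hermitian form in at least four variables over a CM field, and has real rank at least two. The kernel is central by \cite{rap}. It is then trivial by \cite{pr1}, since there is a real place at which the group is not topologically simply connected. See the survey \cite{pr2}.
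\end{enumerate}

\subsubsection{}
Let $X$ be a smooth $K$-variety. An adelic point of $X$ \emph{survives finite descent} if, for every torsor $Z \rightarrow X$ under a finite $K$-group $\Phi$, it lifts to an adelic point of the twist $Z^\tau$ for some $\tau \in H^1(K,\Phi)$. It lies in the \emph{\'etale Brauer--Manin set} if the lift $(z_v)$ can always be chosen so that $\sum_v \inv_v \alpha(z_v) = 0$ for all $\alpha \in \Br(Z^\tau)$. We put $\Br(\tX) = \varinjlim_N \Br(X(N))$.

\begin{lem}
\label{descent}
Suppose that $\tX_{\bar K}$ is simply connected. Suppose given points $x_v \in \tX(K_v)$ for all $v$, almost all of them integral. Then the image of $(x_v)$ in each $X(N)$ survives finite descent. If moreover $\sum_v \inv_v \alpha(x_v) = 0$ for all $\alpha \in \Br(\tX)$, then this image lies in the \'etale Brauer--Manin set.
\end{lem}
\begin{proof}
We have $\pi_1(\tX) = \Gamma_K$. So the pullback to $\tX$ of a $\Phi$-torsor $Z \rightarrow X(N)$ comes from a class $\tau \in H^1(K,\Phi)$. This means that $\tX \rightarrow X(N)$ lifts to a map $\tX \rightarrow Z^\tau$. That map factors through some $X(N')$, so it carries $(x_v)$ to an adelic point and pulls $\Br(Z^\tau)$ back into $\Br(\tX)$. Both claims follow.
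\end{proof}

\subsection{Cohomology of symplectic congruence subgroups}

\subsubsection{}
Let $\Gamma_g(N) \subset \Sp_{2g}(\Z)$ be the principal congruence subgroup. For a torsion abelian group $\Lambda$, put
$$H^i_g(\Lambda) = \varinjlim_N H^i(\Gamma_g(N),\Lambda).$$
This is a discrete $\Sp_{2g}(\hat\Z)$-module. Let $e_1,f_1,\dots,e_g,f_g$ be the standard symplectic basis, and embed $\Sp_4$ in $\Sp_{2g}$ using the first four vectors.

\begin{lem}
\label{excision}
For $g \geq 3$, the image of the restriction map $r: H^i_g(\Lambda) \rightarrow H^i_2(\Lambda)$ is fixed pointwise by $\Sp_4(\hat\Z)$.
\end{lem}
\begin{proof}
We may assume that $\Lambda$ is finite. Let $R$ be the unipotent radical of the stabiliser of the line through $e_3$, and put $P = \Sp_4 \ltimes R$. Write $R(N)$ and $P(N)$ for the intersections of these groups with $\Gamma_g(N)$.

The groups $R(N)$ are finitely generated and nilpotent, hence good in the sense of \cite[I, \S2.6]{serre}. They are cofinal among the subgroups of finite index in $R(\Z)$. So for $b > 0$ the finite group $H^b(R(N),\Lambda)$ restricts to zero on some $R(N')$. By the Hochschild--Serre spectral sequence, the projections $q: P(N) \rightarrow \Gamma_2(N)$ induce an isomorphism
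$$q^*: H^i_2(\Lambda) \rightiso \varinjlim_N H^i(P(N),\Lambda).$$

For $a \in R(\Z)$, the homomorphisms $\gamma \mapsto \gamma$ and $\gamma \mapsto a\gamma a^{-1}$ from $\Gamma_2(N)$ to $P(N)$ are both sections of $q$. In the limit, both therefore induce the inverse of $q^*$. It follows that
$$r(a c) = r(c) \quad \text{for all } c \in H^i_g(\Lambda).$$

The elements $a \in \Sp_{2g}(\Z)$ with this property form a subgroup. It contains $R(\Z)$, and by symmetry the corresponding group for $f_3$. So it contains the integral root groups for the roots $\pm 2\epsilon_3$ and $\pm\epsilon_3 \pm \epsilon_j$, where $j \neq 3$. By the commutator relations it contains all the integral root groups, and so it is $\Sp_{2g}(\Z)$. Finally, for $a \in \Sp_4(\Z)$ we have $a\, r(c) = r(ac) = r(c)$, and $\Sp_4(\Z)$ is dense in $\Sp_4(\hat\Z)$.
\end{proof}

\section{Locally motivic realisations on Shimura varieties}
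\label{S3}

\subsection{A local construction}
Throughout this subsection the datum is symplectic.

\subsubsection{}
Let $A$ be an object, with Weil pairing $\psi$, and let $c \in (F \otimes \Af)^\times$. We write $V_fA\langle c\rangle$ for $V_fA$ with the pairing $\psi(cx,y)$. If one forgets the Galois action, it is isomorphic to $V_fA$. Indeed $H^1(\Q_\ell,H)$ is trivial for every $\ell$, and for almost all $\ell$ the self-dual lattices are isomorphic by Lang's theorem. So over a number field this operation takes realisations to realisations.

Now let $k/\Q_p$ be a finite extension with residue field $\kappa$. Let $A$ be an object over $k$ with good reduction, and let $(A_0,\lambda_0)$ be its special fibre. Let $D = \End^0_B(A_0)$ be the algebra of $B$-linear endomorphisms defined over $\kappa$, with its Rosati involution $\dagger$.

\begin{lem}
\label{cm algebra}
There is a $\dagger$-stable subalgebra $E \subset D$ which contains $F$ and is a product of CM fields $E_i$. On each factor, $\dagger$ is complex conjugation.
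\end{lem}
\begin{proof}
We first find an invertible $\delta \in D$ with $\delta^\dagger = -\delta$. Invertibility is a Zariski open condition on the vector space of skew elements, so it is enough to find one in $D \otimes \bar\Q_\ell$ for some $\ell \neq p$. By Tate's theorem \cite{tate1}, this algebra is the centraliser of the Frobenius $\pi$ in $\End_B(V_\ell A_0) \otimes \bar\Q_\ell$. The latter is a product of matrix algebras with symplectic involution. The element $\pi/\sqrt{\#\kappa}$ is semisimple and lies in the corresponding product of symplectic groups, so it lies in a maximal torus. A general element of the Lie algebra of that torus is skew, is invertible and commutes with $\pi$.

Now take $E = F[\delta]$. A commutative algebra with a positive involution is a product of fields, each stable under the involution. The involution is nontrivial on each factor because $\delta$ is invertible. So each factor is a CM field.
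\end{proof}

\subsubsection{}
Fix such an $E$. Let $E_i^+$ be the maximal totally real subfield of $E_i$, and let $\chi_i$ be the quadratic id\`ele class character of $E_i^+$ attached to $E_i$. We view $c \in (F \otimes \Af)^\times$ as an id\`ele of $E_i^+$ whose archimedean components are $1$.

\begin{prop}
\label{local}
Suppose that $\chi_i(c) = 1$ for all $i$. Then there is an object $A'$ over $k$, with good reduction, and a $\Gamma_k$-equivariant $B$-linear isometry $V_fA' \cong V_fA\langle c \rangle$. The abelian schemes extending $A$ and $A'$ can be taken to have the same $p$-divisible group.
\end{prop}
\begin{proof}
By class field theory, $c$ is the product of an element $u'_i \in E_i^{+,\times}$ and the norm of an id\`ele of $E_i$. Comparing archimedean components shows that $u'_i$ is totally positive. Putting the factors together, we obtain
$$c = z^\dagger u' z, \qquad z \in (E \otimes \Af)^\times,$$
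where $u' \in E$ is symmetric and totally positive. Hence $\lambda_0 u'$ is a positive rational multiple of a polarisation of $A_0$ \cite[\S21]{mum}. Its Rosati involution still induces $*$ on $B$, since $u'$ commutes with $B$.

Let $\cG/\cO_k$ be the $p$-divisible group of the abelian scheme extending $A$. The component $z_p$ is a quasi-isogeny from $\cG_\kappa = A_0[p^\infty]$ to itself. Choose $n$ such that $p^nz_p^{-1}$ is an isogeny, and let $A'_0$ be the quotient of $A_0$ by its kernel. We get an identification $A'_0[p^\infty] = \cG_\kappa$, and a $p$-power quasi-isogeny $f: A'_0 \rightarrow A_0$ which induces $z_p$ on $\cG_\kappa$. Give $A'_0$ the $B$-action $b \mapsto f^{-1}bf$, and put
$$\lambda'_0 = f^\vee \circ \lambda_0 u' \circ f.$$

By the Serre--Tate theorem \cite[1.2.1]{katz}, $A'_0$ lifts to a formal abelian scheme over $\cO_k$ whose $p$-divisible group is $\cG$. By the same theorem, a homomorphism lifts exactly when its effect on $p$-divisible groups does. On $\cG_\kappa$, the element $f^{-1}bf$ induces $z_p^{-1}bz_p = b$, and $\lambda'_0$ induces
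$$z_p^\vee \lambda_0 u' z_p = \lambda_0 z_p^\dagger u' z_p = \lambda_0 c_p.$$
Both lift to $\cG$ up to isogeny, because $B \otimes \Q_p$ acts on $\cG$ up to isogeny and contains $c_p$. So the $B$-action lifts, and so does a positive integer multiple of $\lambda'_0$. Pulling back the Poincar\'e bundle along the graph of that multiple gives a line bundle which is ample on the special fibre. By Grothendieck's existence theorem the formal scheme is therefore an abelian scheme, and the lifted multiple of $\lambda'_0$ is a polarisation.

Let $A'$ be the generic fibre. It has the same Lie algebra as $A$, so it is an object. We have $V_pA' = V_p\cG = V_pA$, and by the last display the pairing is $\psi(c_px,y)$. For $\ell \neq p$, the composite
$$V_\ell A' = V_\ell A'_0 \xrightarrow{\ f\ } V_\ell A_0 \xrightarrow{\ z_\ell^{-1}\ } V_\ell A_0 = V_\ell A$$
is $B$-linear and commutes with Frobenius, so it is $\Gamma_k$-equivariant. It carries the pairing of $A'$ to $\psi(c_\ell x,y)$, because $c_\ell = z_\ell^\dagger u' z_\ell$. These maps preserve the integral Tate modules for almost all $\ell$, so together they give the isometry.
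\end{proof}

\subsubsection{}
In particular the filtered $F$-isocrystal of $A'$, with its $B$-action and pairing, is that of $A$ with the pairing multiplied by $c_p$.

\subsection{Symplectic case}
We can now prove Theorem A, in the following more precise form.

\begin{thm}
\label{main C}
Let the datum be symplectic. Let $A$ be an object over a totally imaginary number field $K$, with good reduction everywhere, and let $u \in F^\times$.
\begin{enumerate}
\item If $N_{F/\Q}(u) > 0$, then $V_fA\langle u\rangle$ is locally motivic, and the local objects can be taken to have good reduction.
\item Suppose that $\End^0_B(A_{\bar K}) = F$ and that $u$ is not totally positive. Then $V_fA\langle u\rangle$ is not motivic over any finite extension of $K$.
\item Suppose in addition that $u$ is not totally negative. Then for no $t \in \Af^\times$ is $V_fA\langle tu \rangle$ motivic over a finite extension of $K$.
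\end{enumerate}
\end{thm}
\begin{proof}
(1) Fix a finite place and use the notation of (\ref{local}). Write $u_f$ for the finite part of the principal id\`ele $u$. The character $\chi_i$ is trivial on $u$, and its component at each real place is the sign character. Hence
$$\chi_i(u_f) = \prod_{\tau: E_i^+ \rightarrow \R} \operatorname{sgn} \tau(u) = \big(\operatorname{sgn} N_{F/\Q}(u)\big)^{[E_i^+:F]} = 1,$$
and (\ref{local}) applies.

(2) Let $A'$ be an object over a finite extension $L/K$, with an isomorphism $\eta: V_fA\langle tu\rangle \rightiso V_fA'$ of realisations over $L$. For now $t \in \Af^\times$ is arbitrary. By Faltings \cite{fal}, $\Hom^0_B(A_L,A') \otimes \Q_\ell$ contains an isomorphism, so there is a $B$-linear isogeny between $A_L$ and $A'$. We may thus assume that $A' = A_L$ as an abelian variety with $B$-action. Its polarisation is then $\lambda u'$, with $u' \in \End_B^0(A_L) = F$ totally positive. By Faltings again, $\eta$ is multiplication by some $a \in (F \otimes \Af)^\times$. Therefore
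\begin{equation}
\label{square}
tu = a^2 u'.
\end{equation}
If $t = 1$, then $u/u'$ is a square at every finite place of $F$. It is therefore a square in $F$, and $u$ is totally positive.

(3) Suppose that (\ref{square}) holds, and put $y = u/u'$. Let $M \subset \R$ be the Galois closure of $F$, and let $\tau,\tau': F \rightarrow M$ be two embeddings. At a place of $M$ above a prime $\ell$ which splits completely, $\tau(y)$ and $\tau'(y)$ both lie in $t_\ell (\Q_\ell^\times)^2$. So $\tau(y)/\tau'(y)$ is a local square at a set of places of density one. By Chebotarev's theorem it is a square in $M$, and in particular it is positive. Thus all conjugates of $u$ have the same sign.
\end{proof}

Part (3) says that the representation $\Gamma_K \rightarrow G(\Af)$ attached to $V_fA\langle u\rangle$ does not become $G(\Af)$-conjugate, on any open subgroup, to the representation attached to a point. The hypothesis on the norm in part (1) cannot be dropped, as the next result shows.

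\begin{prop}
Let $A$ be an object with good reduction over a finite extension $k/\Q_p$. Suppose that $D$ is a field of degree $2n$ over $F$, with $n$ odd. If $u \in F^\times$ and $V_fA\langle u\rangle \cong V_fA'$ for an object $A'$ over $k$, then $N_{F/\Q}(u) > 0$.
\end{prop}
\begin{proof}
By (\ref{cm algebra}), $D$ is a CM field. Let $\chi$ be the associated quadratic character of $D^+$. The variety $A'$ has good reduction by the criterion of N\'eron--Ogg--Shafarevich. By \cite{tate1} we may identify its special fibre, up to $B$-linear isogeny, with $A_0$. The polarisation becomes $\lambda_0u'$, with $u' \in D^+$ totally positive.

Away from $p$, the given isomorphism commutes with Frobenius, so it comes from elements of $D \otimes \Q_\ell$. At $p$ it extends to a quasi-isogeny of $p$-divisible groups \cite{tate2}, whose reduction lies in $D \otimes \Q_p$ \cite{wm}. So $u_f = z^\dagger u' z$ for some $z \in (D \otimes \Af)^\times$. This gives $1 = \chi(u_f) = (\operatorname{sgn} N_{F/\Q}(u))^n$.
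\end{proof}

\subsubsection{}
We give two sources of abelian varieties to which (\ref{main C}) applies. First let $B$ be a totally indefinite quaternion division algebra over $F$, and let $V = B$. The Shimura variety is projective of dimension $[F:\Q]$. Its generic abelian variety has endomorphism algebra $B$, and so do some of its $\bar\Q$-points \cite{noot}. All $\bar\Q$-points have potentially good reduction. Indeed, the rational character group of the toric part of a semistable reduction is a $B$-module of dimension at most $2[F:\Q] < \dim_\Q B$, so it is zero. Combining (\ref{main C}) with (\ref{finite level}) gives the following.

\begin{cor}
\label{quaternion}
Let $B$ be a totally indefinite quaternion division algebra over a totally real field $F \neq \Q$. There is a twisted tower $\tX = \varprojlim X(N)$ of the associated projective Shimura varieties over a number field $K$ such that $\tX(K_v) \neq \emptyset$ for all $v$, while for each finite extension $L/K$ one has $X(N)(L) = \emptyset$ for all sufficiently divisible $N$.
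\end{cor}

The second source is needed for Theorem C.

\begin{lem}
\label{surface}
There is a principally polarised abelian surface $A$ over a number field, with good reduction everywhere, such that $\End^0(A_{\bar\Q}) = \Q(\sqrt5)$.
\end{lem}
\begin{proof}
Put $F = \Q(\sqrt5)$. Let $\mathcal{H}$ be the closure of the Humbert surface of discriminant $5$ in the coarse moduli scheme of principally polarised abelian surfaces over $\Z$. Its generic fibre is geometrically irreducible.

Choose two nonisomorphic primitive quartic CM fields $M_1,M_2$ containing $F$. Since $F$ has narrow class number one, every abelian surface with an action of $\cO_F$ has an $\cO_F$-linear principal polarisation. So $\mathcal{H}$ has a $\bar\Z$-point $y_i$ with complex multiplication by $\cO_{M_i}$, and in particular $\mathcal{H}$ surjects onto $\operatorname{Spec} \Z$. Choose distinct primes $p_i$ which split completely in $M_i$. Then $y_i$ is the canonical lift of its ordinary reduction at a place above $p_i$, so that reduction has geometric endomorphism algebra $M_i$.

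We apply Moret-Bailly's theorem \cite[1.3]{mb} over $\Z[1/p_1p_2]$. For a separated surjective irreducible scheme of finite type with geometrically irreducible generic fibre, it gives an integral point over a number field satisfying prescribed nonempty Galois-stable open conditions on the smooth locus at $p_1$ and $p_2$. No condition is imposed at infinity. We ask that at $p_i$ the point be integral and have the same reduction as a Galois conjugate of $y_i$. The resulting surface has potentially good reduction everywhere. Its geometric endomorphism algebra contains $F$ and embeds in both $M_1$ and $M_2$, so it is $F$.
\end{proof}

\subsection{Unitary case}
The local points in (\ref{quaternion}) survive descent along congruence covers. To treat all finite covers of a projective Shimura variety, we move to a group covered by (\ref{csp}). The construction is different from the one above, and uses the components of the tower.

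\subsubsection{}
Let $E = \Q(\zeta_{12})$, so that $F = \Q(\sqrt3)$. Choose two CM types of $E$ which agree above one real place of $F$ and differ above the other. Let $A_1$ and $A_2$ be abelian surfaces with $E$-actions of these types and compatible polarisations, all defined over a number field $K \supset E$. Since the types differ, there is no nonzero $E$-linear homomorphism between $A_1$ and $A_2$ over $\bar K$.

Let $W = E^3$ with its standard hermitian form. Let $\Delta$ be the alternating group of order $12$, acting on $W$ by cyclic permutations and even sign changes of the coordinates. This representation is absolutely irreducible. On the other hand, every proper subgroup of $\Delta$ is abelian of exponent at most $3$, so it stabilises a line in $W$.

Choose a Galois extension $K'/K$ with group $\Delta$. By weak approximation and Krasner's lemma, we may replace $K$ by a finite extension linearly disjoint from $K'$ so that all places above $2$ split completely in $K'$. Then every decomposition group is a proper subgroup of $\Delta$. Indeed, $\Delta$ has no nontrivial normal subgroup of odd order and is not metacyclic, so it is not a local Galois group in odd residue characteristic.

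\subsubsection{}
Let $A$ be the twist of $A_1^3 \times A_2^3 = (A_1 \times A_2) \otimes_E W$ by $\Gamma_K \rightarrow \Delta$. It is an object for the unitary datum with $B = E$ and $V = H_1(A(\C),\Q)$. The hermitian space $V$ is definite at one real place of $F$ and has signature $(3,3)$ at the other. So the Shimura varieties are projective of dimension $9$, and (\ref{csp}) applies. Put
$$\bV = V_fA = (V_fA_1 \otimes_E W) \oplus (V_fA_2 \otimes_E W),$$
where $\Gamma_K$ acts on $W$ through $\Delta$.

The pair $x = (A,\operatorname{id})$ is a $K$-point of $\tX_\bV$. For $t \in E^1(\Q)\backslash E^1(\Af)$, let $\tX_t$ be the geometric component containing the points $xg$ with $\det g = t$. Since $\sigma(xg) = x \cdot \sigma g \sigma^{-1}$ and $\sigma$ acts $E$-linearly, every $\tX_t$ is stable under $\Gamma_K$.

\begin{thm}
\label{main A}
For all $t$ and all places $v$, the set $\tX_t(K_v)$ is nonempty. For uncountably many $t$, the set $\tX_t(K)$ is empty.
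\end{thm}
\begin{proof}
Fix $v$ and a line $W_v \subset W$ stable under $\Gamma_{K_v}$. It is nondegenerate, because $W$ is definite. For $t \in E^1(\Af)$, let $z$ act as $t$ on $V_fA_1 \otimes_E W_v$ and as the identity on its orthogonal complement in $\bV$. This is an isometry of determinant $t$ which commutes with $\Gamma_{K_v}$. Hence $xz \in \tX_t(K_v)$.

Now consider the isometries of $\bV$ which commute with $E$ and with all of $\Gamma_K$. By Faltings' theorem over $K'$ they preserve the two summands. Each $V_fA_i$ is free of rank one over $E \otimes \Af$, and $W$ is absolutely irreducible, so they act on each summand by a scalar in $E^1(\Af)$. Their determinants are therefore cubes in $E^1(\Af)$.

For a fixed object $A'$ over $K$, any two equivariant isometries $\bV \rightiso V_fA'$ differ by such an element. So the $K$-points $(A',\eta)$ all lie over a single element of
$$Q = E^1(\Af)/E^1(\Q)E^1(\Af)^3.$$
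There are only countably many objects over $K$, so it remains to see that $Q$ is uncountable. The torus $E^1$ splits at each prime $\ell \equiv 1 \bmod 12$, and $\Z_\ell^\times$ then has a quotient of order $3$. So $E^1(\Af)/E^1(\Af)^3$ contains an infinite product of copies of $\Z/3\Z$. Since $E^1(\Q)$ is countable, $Q$ is uncountable.
\end{proof}

\subsubsection{}
Theorem B follows. Choose $t$ with $\tX_t(K) = \emptyset$. By (\ref{finite level}), some finite level $X$ of $\tX_t$ has no $K$-point. The local points above all have underlying abelian variety $A$, so almost all are integral. By (\ref{csp}) and (\ref{descent}) they survive finite descent.

\subsection{Application to the \'etale Brauer--Manin obstruction}
We now prove Theorem C. From here on $B = \Q$, so all the towers are towers of Siegel modular varieties.

\subsubsection{}
\label{siegel setup}
Fix $g \geq 3$, and let $A$ be the surface of (\ref{surface}), with $F = \Q(\sqrt5)$ its endomorphism algebra. Let $C$ be the $(g-2)$th power of a CM elliptic curve, with the product polarisation. Take a totally imaginary number field $K$ over which $A$ and $C$ have good reduction everywhere and all their endomorphisms are defined. Put
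$$\bV_2 = V_fA\langle -1\rangle, \qquad \bV = \bV_2 \oplus V_fC.$$
We use the self-dual lattices given by the integral Tate modules. Let $\tY$ and $\tX$ be the towers of $\bV_2$ and $\bV$. Their finite levels are twists of $\cA_2(N)$ and $\cA_g(N)$, and both towers are geometrically simply connected by (\ref{csp}). Taking the product with $C$ defines a $K$-morphism $j: \tY \rightarrow \tX$.

Since $N_{F/\Q}(-1) = 1$, we may apply part (1) of (\ref{main C}) to the Hilbert datum and then forget the action of $F$. This gives points $y_v \in \tY(K_v)$ for all $v$, integral at every finite place.

\begin{lem}
\label{no points}
For every finite extension $L/K$, the set $\tX(L)$ is empty.
\end{lem}
\begin{proof}
Let $(A',\eta)$ be an $L$-point. By Faltings we may take $A' = A \times C$, with some polarisation, and then $\eta \in \End^0(A \times C) \otimes \Af$. There are no nonzero homomorphisms between $A$ and $C$, so both the polarisation and $\eta$ respect the product decomposition. On the first factor we get $-1 = a^2u'$, with $a \in (F \otimes \Af)^\times$ and $u' \in F$ totally positive. As in (\ref{main C}), this is impossible.
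\end{proof}

\subsubsection{}
Let $\Lambda = \Q/\Z(1)$, and let $\Theta \cong \Sp_4(\hat\Z)$ be the group of isometries of the lattice in $\bV_2$. By the Kummer sequence, the Hodge line bundle $\omega$ gives classes $c_1(\omega) \otimes a \in H^2(\tY,\Lambda)$ for $a \in \Q/\Z$. These map to zero in $\Br(\tY)$. Define a $\Gamma_K$-module
$$M = H^2(\tY_{\bar K},\Lambda)^\Theta \big/ \big(c_1(\omega) \otimes \Q/\Z\big).$$

\begin{lem}
\label{exponent}
After replacing $K$ by a finite extension, the image of $\Gamma_K$ in $\Aut(M)$ is solvable and $M^{\Gamma_K}$ has finite exponent.
\end{lem}
\begin{proof}
The map from $\tY$ to the stack $\cA_2$ is defined over $K$, and over $\bar K$ it is Galois with group $\Theta$. As $H^1(\tY_{\bar K},\Lambda) = 0$, the Hochschild--Serre spectral sequence gives a $\Gamma_K$-equivariant exact sequence
$$H^2(\cA_{2,\bar K},\Lambda) \rightarrow H^2(\tY_{\bar K},\Lambda)^\Theta \rightarrow H^3(\Theta,\Lambda).$$
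The first group is $\Hom(H_2(\Sp_4(\Z),\Z),\Lambda)$. The space $H^2(\Sp_4(\Z),\Q)$ is one-dimensional and is spanned by $c_1(\omega)$ \cite{lw}. So $c_1(\omega) \otimes \Q/\Z$ has finite index in the first group. We obtain an exact sequence
$$0 \rightarrow M_0 \rightarrow M \rightarrow H^3(\Theta,\Lambda)$$
with $M_0$ finite. Enlarge $K$ so that $\Gamma_K$ acts trivially on $M_0$.

Let $\varepsilon: \Gamma_K \rightarrow \hat\Z^\times$ be the cyclotomic character. An element $\sigma \in \Gamma_K$ acts on $H^3(\Theta,\Lambda)$ through $\varepsilon(\sigma)$ on the coefficients, and through conjugation on $\Theta$ by a similitude of multiplier $\varepsilon(\sigma)$. Conjugation by scalars or by elements of $\Theta$ acts trivially on cohomology. This has two consequences.

First, the kernel of $\varepsilon$ acts trivially on $H^3(\Theta,\Lambda)$. It therefore acts on $M$ through the abelian group $\Hom(M/M_0,M_0)$, so the image of $\Gamma_K$ is solvable.

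Second, $\sigma^2$ is the product of a scalar and an element of $\Theta$, so it acts on $H^3(\Theta,\Lambda)$ as multiplication by $\varepsilon(\sigma)^2$. Since $\varepsilon$ has open image, the elements $\varepsilon(\sigma)^2 - 1$ topologically generate an ideal $w\hat\Z$ for some integer $w \geq 1$. Then $w$ kills $H^3(\Theta,\Lambda)^{\Gamma_K}$, and $w \cdot \#M_0$ kills $M^{\Gamma_K}$.
\end{proof}

\subsubsection{}
Enlarge $K$ as in the lemma, and base change the points $y_v$. Let $n \geq 5$ be an integer which kills $M^{\Gamma_K}$. Let $L/K$ be an extension of degree $n$ whose Galois closure has group $S_n$; such extensions exist by Hilbert's irreducibility theorem. It has no intermediate fields and its Galois closure is not solvable, so it is linearly disjoint from every solvable Galois extension of $K$. Hence $\Gamma_L$ and $\Gamma_K$ have the same image in $\Aut(M)$, and
$$M^{\Gamma_L} = M^{\Gamma_K}.$$
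For a place $v'$ of $L$ above $v$, let $x_{v'} \in \tX(L_{v'})$ be the image of $j(y_v)$.

\begin{prop}
\label{orthogonal}
For every $\alpha \in \Br(\tX_L)$ we have $\sum_{v'} \inv_{v'} \alpha(x_{v'}) = 0$.
\end{prop}
\begin{proof}
The class $\alpha$ is torsion, since it comes from a smooth variety. By the Kummer sequence it lifts to some $\tilde\alpha \in H^2(\tX_L,\Lambda)$. Put
$$\beta = \cores_{L/K}(j^*\tilde\alpha) \in H^2(\tY,\Lambda).$$

Choose symplectic bases of the lattice in $\bV_2$ and of $H_1(C(\C),\Z)$. The map $j^*: H^2(\tX_{\bar K},\Lambda) \rightarrow H^2(\tY_{\bar K},\Lambda)$ then becomes the restriction map of (\ref{excision}). So the geometric class of $j^*\tilde\alpha$ is $\Theta$-invariant, and it defines an element $\xi \in M^{\Gamma_L} = M^{\Gamma_K}$. The geometric class of $\beta$ is also $\Theta$-invariant, and its image in $M$ is
$$\sum_{\sigma \in \Gamma_K/\Gamma_L} \sigma\xi = n\xi = 0.$$

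Thus $\beta - c_1(\omega) \otimes a$ vanishes on $\tY_{\bar K}$ for some $a \in \Q/\Z$. Since $\tY_{\bar K}$ is connected and $H^1(\tY_{\bar K},\Lambda) = 0$, this difference comes from $H^2(K,\Lambda) = \Br(K)$. Passing to Brauer groups, we find that $\cores_{L/K}(j^*\alpha)$ is the image of some $\alpha_0 \in \Br(K)$. Corestriction preserves local invariants, so
$$\sum_{v'} \inv_{v'}\alpha(x_{v'}) = \sum_v \inv_v \big(\cores_{L/K} j^*\alpha\big)(y_v) = \sum_v \inv_v \alpha_0 = 0. \qedhere$$
\end{proof}

\subsubsection{}
To finish the proof of Theorem C, let $S$ be a finite set of places of $L$. By (\ref{no points}) and (\ref{finite level}), there is a multiple $N$ of $12$ such that $X = X_\bV(N)_L$ has no $S$-integral point. The points $x_{v'}$ are integral at every finite place. By (\ref{orthogonal}) and (\ref{descent}), their image lies in the \'etale Brauer--Manin set of $X$. This proves the theorem.

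\subsubsection{}
\label{final}
We close by indicating what would be needed to combine Theorems B and C, that is, to find a projective twisted Shimura variety with no rational point and a nonempty \'etale Brauer--Manin set. The natural candidates are those of (\ref{quaternion}) with $[F:\Q] \geq 3$. We do not prove either of the following steps.
\begin{enumerate}
\item One must show that the tower is geometrically simply connected. This is a case of Serre's congruence subgroup conjecture, for an anisotropic form of $SL_2$.
\item One must find a substitute for (\ref{excision}), showing that the adelic group acts trivially on $H^2$ of the tower with torsion coefficients. Our argument uses unipotent subgroups, so it does not apply to an anisotropic group.
\end{enumerate}
Given these, we expect the proofs of (\ref{exponent}) and (\ref{orthogonal}) to carry over, with the partial Hodge bundles in place of $\omega$.

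\end{document}
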